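\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\aleq}{\lesssim}
\newcommand{\ageq}{\gtrsim}
\newcommand{\hn}[1]{|#1|_{*}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tv}{\tilde v}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
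\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Transonic small disturbance flow]{On the Existence of Transonic Small Disturbance Flow Past a Thin Airfoil}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the steady transonic small disturbance equation has an entropy solution of finite energy for flow past a symmetric airfoil, for every subsonic free stream. The profile may have corners and rounded edges. No smallness condition and no a priori bound is assumed. The main tool is a compactness theorem for unbounded approximate solutions that may cross the sonic line. It uses a family of entropies whose production has a sign, and a rigidity result for Young measures with finitely many moments.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $K>0$, and let the graphs of $\pm F$ over $[0,1]$ describe a thin symmetric airfoil. In the transonic scaling, steady flow past the airfoil is governed by the small disturbance, or K\'arm\'an--Guderley, problem \cite{CC86}
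\begin{equation}\label{eq:tsd}
\begin{cases}
(K\varphi_x-\frac12\varphi_x^2)_x+\varphi_{yy}=0&\text{in }\R^2_+=\{y>0\},\\
\varphi_y=F'(x)&\text{on }\{y=0\},\\
\nabla\varphi\to0&\text{at infinity}.
\end{cases}
\end{equation}
The sign of the similarity parameter $K$ means that the free stream is subsonic. In terms of $U=(u,v)=(\varphi_x-K,\varphi_y)$ the equation reads
\begin{equation}\label{eq:sys}
(u^2/2)_x-v_y=0,\qquad v_x-u_y=0 .
\end{equation}
This system is elliptic where $u<0$ and hyperbolic where $u>0$. Shocks are to be expected as soon as there is a supersonic zone \cite{M56}. They are selected by the entropy inequality
\begin{equation}\label{eq:classical}
(u^3/3+v^2/2)_x-(uv)_y\le0,
\end{equation}
which says that $u$ jumps down in the direction of the flow.

Solutions of \eqref{eq:tsd} have been computed since the work of Murman and Cole \cite{MC71}; see also \cite{EO80}. To our knowledge their existence has remained open. DiPerna \cite{D85} proposed compensated compactness for this equation and obtained weak solutions under a priori assumptions on the approximations; see the account in \cite{C10}. \v Cani\'c, Keyfitz and Lieberman \cite{CKL00} constructed small perturbations of a uniform transonic shock. For the full potential equation, subsonic and sonic-subsonic flows past a profile exist \cite{B54,CDSW07}. The transonic theorems of Morawetz \cite{M85,M95} assume that the approximations stay in a compact set of states, and Chen, Slemrod and Wang \cite{CSW08} verified part of this assumption. The existence theorem of Chen, Giron and Schulz \cite{CGS24} concerns flows that are supersonic everywhere.

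We solve \eqref{eq:tsd} without any such assumption. By a \emph{profile} we mean a continuous function $F:\R\to\R$ that vanishes outside $(0,1)$ and satisfies
\begin{equation}\label{eq:profile}
F\in C^2(\R\setminus\Sigma),\qquad |F''(x)|\le C\dist(x,\Sigma)^{-3/2}
\end{equation}
for some finite set $\Sigma\supset\{0,1\}$. This includes parabolic arcs, double wedges, ellipses and the closed symmetric NACA sections.

Our solutions satisfy a whole family of entropy inequalities. For $z$ in the upper half-plane $\C_+$, let $m=m(z;U)$ be the unique root in $\C_+$ of
\begin{equation}\label{eq:cubic}
um-m^3/3=z-v,
\end{equation}
and set
\begin{equation}\label{eq:Hz}
Q^z(U)=\Im\Big(\frac{um^2}2-\frac{m^4}4\Big),\qquad
E^z(U)=\Im\Big(\frac{um^3}2-\frac{m^5}{10}-u^2m\Big).
\end{equation}

\begin{theorem}\label{th:existence}
Let $K>0$ and let $F$ be a profile. Then there is $\varphi\in C(\overline{\R^2_+})$ with $\varphi_x\in L^2\cap L^3(\R^2_+)$ and $\varphi_y\in L^2(\R^2_+)$ such that
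\begin{equation}\label{eq:weak}
\int_{\R^2_+}\Big((K\varphi_x-\tfrac12\varphi_x^2)\zeta_x+\varphi_y\zeta_y\Big)+\int_0^1F'(x)\zeta(x,0)\,dx=0\qquad\forall\zeta\in C_c^\infty(\R^2).
\end{equation}
Moreover, in the sense of distributions in $\R^2_+$, the field $U=(\varphi_x-K,\varphi_y)$ satisfies \eqref{eq:classical} and
\begin{equation}\label{eq:entropy}
E^z(U)_x-Q^z(U)_y\le0\qquad\forall z\in\C_+ .
\end{equation}
\end{theorem}

The condition at infinity holds in the form $\nabla\varphi\in L^2$. We have no pointwise bounds, so the proof needs a compactness theorem that works with integral bounds only. This is our second main result.

\begin{theorem}\label{th:compactness}
Let $\Omega\subset\R^2$ be open and let $U_n=(u_n,v_n)$ be bounded in $L^3_{loc}(\Omega)\times L^2_{loc}(\Omega)$. Assume that for each $z\in\C_+$ there are $R_n^z\to0$ in $W^{-1,6/5}_{loc}(\Omega)$ with
\[
E^z(U_n)_x-Q^z(U_n)_y\le R^z_n\qquad\text{for all large }n .
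\]
Then a subsequence of $U_n$ converges almost everywhere, and its limit satisfies \eqref{eq:entropy} in $\Omega$.
\end{theorem}

Let us describe the proofs and what they owe to earlier work. Roots of polynomials are known to generate conservation laws for dispersionless Lax equations, cf.\ \cite{Z80}. The point here is that the particular entropies \eqref{eq:Hz} are dissipated in both the elliptic and the hyperbolic region, by an artificial viscosity of the type used in \cite{M85,CSW08}. A distribution with a sign is a measure, so Murat's lemma \cite{Mu81,Br81} turns this sign into compactness. That gives Tartar's commutation relation \cite{T79} for the Young measure.

Young measures with unbounded support have been reduced for isentropic gas dynamics \cite{LPT94,LW07}. For equations of mixed type the known arguments use entropies of exponential growth, which cannot be integrated against our measures. We show that the commutation relation itself improves the integrability, first to all moments and then to all exponential moments. After that, exponential entropies can be used in the manner of Lax \cite{L71}, DiPerna \cite{D83} and Morawetz \cite{M85}. Finally, the integral bounds come from multiplying one entropy balance by the potential. For Burgers' equation this device appears in \cite{DOW04}.

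Section~\ref{s:prelim} collects notation and the properties of \eqref{eq:Hz}. In Section~\ref{s:hom} we construct homogeneous entropies, and in Section~\ref{s:young} we use them to reduce the Young measure. Theorem~\ref{th:compactness} is proved in Section~\ref{s:compact} and Theorem~\ref{th:existence} in Section~\ref{s:exist}. The standard results that we quote are stated in the appendix.

\section{Notation and Preliminaries}\label{s:prelim}

We write $A\aleq B$ if $A\le CB$ for a constant $C$ that does not depend on the variables under discussion, and $A\approx B$ if also $B\aleq A$. On the state space we use the dilations and the gauge
\[
\tau\cdot U=(\tau^2u,\tau^3v),\qquad \hn U=(|u|^3+v^2)^{1/6},\qquad S=\{\hn U=1\}.
\]
Degrees of homogeneity always refer to these dilations.

An \emph{entropy pair} is a real or complex pair $X=(Q,E)$ of functions of $U$ with
\begin{equation}\label{eq:pair}
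Q_u=E_v,\qquad E_u=uQ_v .
\end{equation}
Examples are $(u,v)$, $(v,u^2/2)$ and $(uv,u^3/3+v^2/2)$. We call $a=Q_v$ and $b=E_v$ the \emph{multipliers} of $X$. They satisfy $b_v=a_u$ and $b_u=ua_v$. We put
\[
\D X(U)=E(U)_x-Q(U)_y,\qquad (Q,E)\wedge(Q',E')=QE'-EQ' .
\]
If $U$ is of class $C^1$, then $\D X(U)=a(uu_x-v_y)+b(v_x-u_y)$.

For $z\in\C_+$ the cubic \eqref{eq:cubic} has no real root. The number of its roots in $\C_+$ is therefore independent of $U$, and it is one at $U=0$. So $m$ is well defined, holomorphic in $z$ and real analytic in $U$. We always write $m=\xi+i\eta$. From \eqref{eq:cubic} we read off
\begin{gather}
m(\tau^3z;\tau\cdot U)=\tau\, m(z;U),\qquad |m|\aleq\hn U+|z|^{1/3},\label{eq:scale}\\
\partial_zm=-m_v=\frac1{u-m^2},\qquad m_u=m\,m_v,\label{eq:der}\\
\Im z=\eta\,(u-\xi^2+\eta^2/3),\qquad \Re z-v=\xi\,(u+\eta^2-\xi^2/3).\label{eq:reim}
\end{gather}
Both brackets in \eqref{eq:reim} are positive, and in particular $\eta^2>-3u$.

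\begin{lemma}\label{la:basic}
Let $H_z=(Q^z,E^z)$ and $M_z=(m,m^2/2-u)$.
\begin{enumerate}[$(a)$]
\item Both are entropy pairs. The multipliers of $H_z$ are $a=-\eta$ and $b=-\xi\eta$, and $H_{z_1}-H_{z_0}=\Im\int_{z_0}^{z_1}M_z\,dz$.
\item If $U\in L^3_{loc}\times L^2_{loc}$ satisfies \eqref{eq:sys} and \eqref{eq:entropy}, then it satisfies \eqref{eq:classical}.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ For $M_z$ this follows from \eqref{eq:der}. By \eqref{eq:der}, the pair of polynomials in \eqref{eq:Hz} has $z$-derivative $M_z$, $v$-derivative $-M_z$ and $u$-derivative $(-m^2/2,-um)$. Now take imaginary parts.

$(b)$ For $z=i/3$ we have $m=i-iu-v+O(\hn U^4)$ near $U=0$. Hence the pair $(Q,E)=H_{i/3}-H_{i/3}(0)+(v,u^2/2)$ satisfies
\[
Q=uv+O(\hn U^6),\qquad E=u^3/3+v^2/2+O(\hn U^7)
\]
there, and $|Q|\aleq\hn U^5$, $|E|\aleq\hn U^6$ everywhere. By \eqref{eq:scale},
\[
\big(\tau^{-5}Q(\tau\cdot U),\tau^{-6}E(\tau\cdot U)\big)=\tau^{-1}H_{i/(3\tau^3)}(U)+\tau^{-2}(v,u^2/2)+\text{const}.
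\]
Thus $\D$ of the left-hand side is nonpositive. Let $\tau\to0$ and use dominated convergence.
\end{proof}

For $\eps\in(0,1)$ put $\sigma=\sigma(u)=\max\{|u|,\sqrt\eps\}$. Our viscous system is
\begin{equation}\label{eq:visc}
uu_x-v_y=\eps\dv(\sigma\nabla u)+S_1,\qquad v_x-u_y=\eps\Delta v+S_2 .
\end{equation}

\begin{lemma}[Sign of the dissipation]\label{la:sign}
Let $U\in W^{2,p}_{loc}$, $p>2$, solve \eqref{eq:visc}, and let $X$ be a smooth entropy pair. Then
\begin{equation}\label{eq:balance}
\D X(U)=\dv V-\mu+aS_1+bS_2,
\end{equation}
where
\[
V=\eps(a\sigma\nabla u+b\nabla v),\qquad
\mu=\eps\, a_u(\sigma|\nabla u|^2+|\nabla v|^2)+\eps\, a_v(\sigma+u)\nabla u\cdot\nabla v .
\]
If $X=H_z$ and $\Im z\ge3\eps^{3/4}$, then $\mu\ge0$.
\end{lemma}

\begin{proof}
The identity follows from the chain rule. We have $\mu\ge0$ if $a_u\ge c|a_v|$, where $c=(\sigma+u)/(2\sqrt\sigma)$. For $a=-\eta$, \eqref{eq:der} gives
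\[
a_u\pm c\,a_v=\Im\frac{m\pm c}{u-m^2}=\frac{\eta\,\big((\xi\pm c)^2+\eta^2+u-c^2\big)}{|u-m^2|^2}.
\]
So it suffices to check $\eta^2+u\ge c^2$. If $u\ge\sqrt\eps$, then $c^2=u$. If $u\le-\sqrt\eps$, then $c=0$ and $\eta^2>-3u$. If $|u|\le\sqrt\eps$, then $c^2\le\sqrt\eps$. In this last case $\eta^2\ge2\sqrt\eps$, since otherwise \eqref{eq:reim} would give $\Im z<3\eps^{3/4}$.
\end{proof}

\section{Homogeneous Entropy Pairs}\label{s:hom}

We say that a pair has \emph{level} $\kappa$ if its components are homogeneous of degrees $3\kappa+1$ and $3\kappa+2$. Put
\[
\dd=9v^2-4u^3,\qquad\cI=\{\dd<0\},\qquad\cO=\{\dd>0\},\qquad U_\pm=(\pm\tfrac13,0).
\]
The sets $\cI$ and $\cO$ are connected, $U_+\in\cI$ and $U_-\in\cO$. On $\cI\cup\cO$ the cubic \eqref{eq:cubic} with $z=0$ has simple roots, and on $\cI$ they are real.

\begin{lemma}\label{la:ode}
Let $X,X'$ be real analytic entropy pairs of level $\kappa$ on $\cI$, respectively on $\cO$.
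\begin{enumerate}[$(a)$]
\item If $X$ vanishes at $U_+$, respectively at $U_-$, then $X\equiv0$.
\item $X\wedge X'$ is a constant multiple of $|\dd|^{\kappa+1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Euler's identity and \eqref{eq:pair} give
\begin{equation}\label{eq:euler}
3vQ_v+2uE_v=(3\kappa+1)Q,\qquad 2u^2Q_v+3vE_v=(3\kappa+2)E .
\end{equation}
This is a linear differential equation in $v$, which is regular where $\dd\ne0$. In $(a)$, uniqueness and homogeneity show that $X$ vanishes on an open set, hence everywhere. For $(b)$, Liouville's formula gives $W_v=(\kappa+\frac12)\dd_vW/\dd$ for $W=X\wedge X'$. So $W|\dd|^{-\kappa-1/2}$ has zero $v$-derivative and is invariant under dilations. It is therefore constant.
\end{proof}

By \eqref{eq:scale} and the analyticity of $m(i;\cdot)$ at $U=0$, there is an expansion
\begin{equation}\label{eq:expansion}
M_{i\lambda}(U)=\sum_{n\ge-1}P_n(U)\,\lambda^{(1-n)/3}\qquad\text{for }\lambda>C\hn U^3 .
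\end{equation}
Here $P_n$ is a polynomial entropy pair with components of degrees $n$ and $n+1$. In particular $P_{-1}$ and $P_0$ are constant. Let $R_N(\lambda,U)=M_{i\lambda}(U)-\sum_{n<N}P_n(U)\lambda^{(1-n)/3}$.

\begin{proposition}\label{pr:XY}
For $\Re\kappa>-\frac12$ there are pairs $X_\kappa,Y_\kappa$ of level $\kappa$ with the following properties. They are continuous on $\R^2\setminus\{0\}$, real for real $\kappa$, and real analytic entropy pairs on $\cI\cup\cO$. They depend holomorphically on $\kappa$ as elements of $C(S;\C^2)$, and
\begin{equation}\label{eq:values}
\begin{aligned}
X_\kappa(U_-)&=(1,0),&X_\kappa(U_+)&=(-2\sin\tfrac{\pi\kappa}2,0),\\
Y_\kappa(U_-)&=(0,1),&Y_\kappa(U_+)&=(0,2\cos\tfrac{\pi\kappa}2).
\end{aligned}
\end{equation}
If $\kappa>0$ and $N-1<3\kappa+1<N$ with $N\in\Z$, they are multiples of the imaginary and the real part, respectively, of
\begin{equation}\label{eq:mellin}
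\int_0^\infty R_N(\lambda,U)\,\lambda^{\kappa-1}\,d\lambda .
\end{equation}
\end{proposition}

\begin{proof}
Let $U$ range over a compact subset of $\R^2\setminus\{0\}$, and take $\lambda_0$ so large that \eqref{eq:expansion} converges uniformly for $\lambda\ge\lambda_0/2$. We claim that
\begin{equation}\label{eq:half}
|\partial_\lambda M_{i\lambda}|\aleq\lambda^{-1/2}\qquad\text{for }0<\lambda\le\lambda_0 .
\end{equation}
Indeed, $|u-m^2|\ge\frac12\eta(|m|^2+|u|)^{1/2}$. For $u>0$ this is seen by factoring $u-m^2$, and for $u\le0$ it follows from $|m|^2\ge3|u|$. By \eqref{eq:cubic} we have $|m|^2+|u|\ageq1$, and by \eqref{eq:reim} we have $\lambda\le\eta|u-m^2|$. Hence $|u-m^2|^2\ageq\lambda$, and \eqref{eq:half} follows from \eqref{eq:der}.

Define
\[
\widehat X_\kappa=\int_0^{\lambda_0}\lambda^\kappa\,\partial_\lambda\Im M_{i\lambda}\,d\lambda+\sum_{n\ge-1}\frac{n-1}{3\kappa+1-n}\,\lambda_0^{\kappa+(1-n)/3}\,\Im P_n ,
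\]
and define $\widehat Y_\kappa$ in the same way with real parts. These expressions do not depend on $\lambda_0$, so they have level $\kappa$. By \eqref{eq:half} they are meromorphic in $\Re\kappa>-\frac12$ with values in $C(S;\C^2)$. On $\cI\cup\cO$ the root $m$ is analytic in $(\lambda,U)$ up to $\lambda=0$. There $\widehat X_\kappa$ and $\widehat Y_\kappa$ are real analytic entropy pairs, and they are meromorphic in $\Re\kappa>-1$. For $-1<\kappa<-\frac23$ the sum equals the integral over $(\lambda_0,\infty)$.

At $U_\pm$ we have $m=i\eta$ and $3\lambda=\eta^3\pm\eta$. So for such $\kappa$,
\[
\widehat X_\kappa(U_\pm)=3^{-\kappa}(I_0^\pm,0),\qquad\widehat Y_\kappa(U_\pm)=-3^{-\kappa}(0,I_1^\pm),
\]
where, in terms of the Beta function,
\begin{align*}
I_j^+&=\int_0^\infty\eta^j(\eta^3+\eta)^\kappa\,d\eta=\tfrac12\mathrm B\big(\tfrac{\kappa+j+1}2,-\tfrac{3\kappa+j+1}2\big),\\
I_j^-&=\int_1^\infty\eta^j(\eta^3-\eta)^\kappa\,d\eta=\tfrac12\mathrm B\big(\kappa+1,-\tfrac{3\kappa+j+1}2\big).
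\end{align*}
The reflection formula gives $I^+_j/I^-_j=\sin\pi(\kappa+1)/\sin\frac{\pi(\kappa+j+1)}2$. Therefore the meromorphic families $X_\kappa=3^\kappa\widehat X_\kappa/I_0^-$ and $Y_\kappa=-3^\kappa\widehat Y_\kappa/I_1^-$ satisfy \eqref{eq:values}. They have no poles. Otherwise the leading Laurent coefficient would be a homogeneous entropy pair vanishing at $U_\pm$, which is zero by Lemma~\ref{la:ode}$(a)$.

Finally, let $\kappa>0$ and $N-1<3\kappa+1<N$. Then $\widehat Y_\kappa+i\widehat X_\kappa=\int_0^\infty\lambda^\kappa\partial_\lambda R_N\,d\lambda$, which is $-\kappa$ times \eqref{eq:mellin}. The continued values of $I_j^-$ are finite and nonzero because $3\kappa\notin\Z$.
\end{proof}

Comparing values at $U_\pm$ and using Lemma~\ref{la:ode}$(a)$, we obtain the following fact.
\begin{equation}\label{eq:poly}
\begin{minipage}{0.86\textwidth}
A polynomial entropy pair of degrees $(n,n+1)$, with $n\ge0$ and $n\not\equiv1$ mod $3$, is a multiple of $X_{(n-1)/3}$ if $n$ is even and of $Y_{(n-1)/3}$ if $n$ is odd.
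\end{minipage}
\end{equation}
Indeed, $-2\sin\frac{\pi(n-1)}6=(-1)^{n/2}$ in the first case and $2\cos\frac{\pi(n-1)}6=(-1)^{(n+1)/2}$ in the second.

The next result is the source of higher integrability.

\begin{proposition}\label{pr:positive}
Let $\kappa\ge\frac12$ and $J_h=X_{\kappa-h}\wedge Y_{\kappa+h}$. Then some real linear combination of the functions $J_h$, $-\kappa<h<\kappa$, is strictly positive on $S$.
\end{proposition}

\begin{proof}
Suppose not. By the Hahn--Banach theorem there is a nonzero measure $\omega\ge0$ on $S$ with $\int J_h\,d\omega=0$ for $|h|<\kappa$. By analyticity this holds for $|h|<\kappa+\frac12$. Put $s=\sin\pi\kappa$. From \eqref{eq:values},
\begin{equation}\label{eq:Jvalues}
J_h(U_-)=1,\qquad J_h(U_+)=2(\sin\pi h-s).
\end{equation}

\underline{Step 1: the case $\kappa=\frac12$.} By \eqref{eq:poly}, $J_{1/6}$ is a nonzero multiple of $(u,v)\wedge(v,u^2/2)=u^3/2-v^2$. Likewise $J_{5/6}$ is a nonzero multiple of $u^3/3+v^2/2$. Hence $\int v^2d\omega=0$, and $\omega$ is carried by the two points $(\pm1,0)$. Taking $h=\frac12$ and then $h=0$ in \eqref{eq:Jvalues}, we find $\omega=0$. From now on $\kappa>\frac12$.

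\underline{Step 2: the set $\cO$.} Evaluating \eqref{eq:euler} at $U_\pm$ and using Lemma~\ref{la:ode}$(a)$, we get on $\cI\cup\cO$
\[
\partial_vX_\kappa=-\tfrac32(3\kappa+1)Y_{\kappa-1},\qquad\partial_vY_\kappa=\tfrac92(3\kappa+2)X_{\kappa-1}.
\]
The same holds with $\kappa+1$ in place of $\kappa$. So $\partial_v^2(X_{\kappa+1}\wedge Y_{\kappa+1})$ is a linear combination of $J_{-1}$, $J_0$ and $J_1$. By Lemma~\ref{la:ode}$(b)$ and \eqref{eq:values}, up to positive constant factors,
\[
J_0=|\dd|^{\kappa+\frac12}(\mathbf 1_\cO-2s\mathbf 1_\cI),\qquad
X_{\kappa+1}\wedge Y_{\kappa+1}=|\dd|^{\kappa+\frac32}(\mathbf 1_\cO+2s\mathbf 1_\cI).
\]
Differentiating the second function twice gives a multiple of $J_0$ plus a positive multiple of
\[
W=v^2|\dd|^{\kappa-\frac12}(\mathbf 1_\cO+2s\mathbf 1_\cI).
\]
By continuity, $W$ is a combination of $J_{-1},J_0,J_1$ on all of $S$. If $s\le0$, then $\int J_0\,d\omega=0$ gives $\omega(\cO)=0$. If $s>0$, then $\int W\,d\omega=0$ shows that the restriction of $\omega$ to $\cO$ is carried by the point $(-1,0)$.

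\underline{Step 3: the remaining set.} For $U\in\overline\cI$ let $p_1\le p_2\le p_3$ be the roots of $P(p)=v+up-p^3/3$. For $\gamma>0$ set
\[
L^+_\gamma=\int_{p_2}^{p_3}|P|^\gamma\,(1,p)\,dp,\qquad L^-_\gamma=\int_{p_1}^{p_2}|P|^\gamma\,(1,p)\,dp .
\]
These pairs have level $\gamma$, are continuous on $\overline\cI$ and are real analytic on $\cI$. They are entropy pairs: $Q_u=E_v$ is immediate, and $E_u-uQ_v$ is the integral of $-\partial_p|P|^\gamma$.

Suppose $p_2<p_3$, and let $\lambda_1$ be the maximum of $P$ on $[p_2,p_3]$. Then
\[
L^+_\gamma=\gamma\int_0^{\lambda_1}\lambda^{\gamma-1}\ell(\lambda)\,(1,c(\lambda))\,d\lambda,
\]
where $\ell(\lambda)$ and $c(\lambda)$ are the length and the midpoint of $\{p>p_2:P(p)>\lambda\}$. The roots of $P-\lambda$ have sum zero, and the smallest one decreases strictly with $\lambda$. So $c$ is strictly increasing, and Chebyshev's integral inequality gives $L^+_\gamma\wedge L^+_{\gamma'}>0$ for $\gamma<\gamma'$. By symmetry, $L^-_\gamma\wedge L^-_{\gamma'}<0$ if $p_1<p_2$. Thus, for $0<h<\kappa$,
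\[
J:=L^+_{\kappa-h}\wedge L^+_{\kappa+h}-L^-_{\kappa-h}\wedge L^-_{\kappa+h}>0\qquad\text{on }\overline\cI\cap S .
\]
We have $L^\pm_\gamma(U_+)=(\alpha_\gamma,\pm\beta_\gamma)$, where $\alpha_\gamma,\beta_\gamma$ are positive and continuous in $\gamma$. If $\gamma\notin\Z$, Lemma~\ref{la:ode}$(a)$ gives
\[
L^\pm_\gamma=-\frac{\alpha_\gamma}{2\sin(\pi\gamma/2)}X_\gamma\pm\frac{\beta_\gamma}{2\cos(\pi\gamma/2)}Y_\gamma .
\]
Hence, if $\kappa\pm h\notin\Z$,
\[
J=\frac{\alpha_{\kappa-h}\beta_{\kappa+h}}{\sin\pi h-s}\,J_h+\frac{\beta_{\kappa-h}\alpha_{\kappa+h}}{\sin\pi h+s}\,J_{-h}.
\]
We use this formula to extend $J$ to $\R^2\setminus\{0\}$. Then $\int J\,d\omega=0$, and $J(U_-)$ is the sum of the two coefficients.

If $s\le0$, take any admissible $h$. If $0<s<1$, take $h=\frac12$, so that both coefficients are positive. If $s=1$, then $\kappa\ge\frac52$, and we take $h\ne\frac32$ so close to $\frac32$ that the second coefficient dominates. In each case $J>0$ on $\supp\omega$ by Step 2. This is a contradiction.
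\end{proof}

\section{Reduction of the Young Measure}\label{s:young}

Let $\nu$ be a probability measure on $\R^2$, and write $\av f=\int f\,d\nu$. We say that two pairs $X,X'$ \emph{commute} if
\[
\av{X\wedge X'}=\av X\wedge\av{X'} .
\]
This relation is bilinear, and it holds whenever one of the pairs is constant.

\begin{theorem}\label{th:young}
Assume that $\av{|u|^3+v^2}<\infty$ and that any two of the pairs $\Re M_z$, $\Im M_z$, $z\in\C_+$, commute. Then $\nu$ is a Dirac mass.
\end{theorem}

The hypotheses of Theorem~\ref{th:young} are in force throughout this section.

\subsection{Polynomial moments}

\begin{lemma}\label{la:commute}
Let $\kappa,\kappa'>0$ and $\av{\hn U^{3(\kappa+\kappa')+3}}<\infty$. Then $X_\kappa$ and $Y_\kappa$ commute with $X_{\kappa'}$ and $Y_{\kappa'}$.
\end{lemma}

\begin{proof}
Let $X'$ be a pair whose components are $O(1+\hn U^{3\kappa'+1})$ and $O(1+\hn U^{3\kappa'+2})$, and which commutes with all $\Re M_z$ and $\Im M_z$. We claim that it commutes with $X_\kappa$ and $Y_\kappa$. Approximating $\kappa$ from below, we may assume $N-1<3\kappa+1<N$ with $N\in\Z$.

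For $n\ge1$ we have $|R_n|\aleq\lambda^{(1-n)/3}$ on $S$ for all $\lambda>0$. By scaling, the components of $\lambda^{(n-1)/3}R_n$ are bounded by $C\hn U^n$ and $C\hn U^{n+1}$, and this pair tends to $P_n$ as $\lambda\to\infty$. By induction and dominated convergence, $X'$ commutes with $\Re P_n$ and $\Im P_n$ for $n<N$. Hence it commutes with $\Re R_N$ and $\Im R_N$. The integral \eqref{eq:mellin} converges absolutely, with bounds $C\hn U^{3\kappa+1}$ and $C\hn U^{3\kappa+2}$ for its components. So the claim follows from Fubini's theorem.

Apply the claim first to $X'=\Re M_z$ and $X'=\Im M_z$. Then apply it, with $\kappa$ and $\kappa'$ exchanged, to $X'=X_\kappa$ and $X'=Y_\kappa$.
\end{proof}

The next argument is a variant of Landau's theorem on Mellin transforms of positive measures. It plays the role of Gehring's lemma \cite{G73}.

\begin{proposition}\label{pr:moments}
All moments of $\nu$ are finite.
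\end{proposition}

\begin{proof}
Let $\kappa_*=\sup\{\kappa:\av{\hn U^{6\kappa+3}}<\infty\}$, so that $\kappa_*\ge\frac12$. Suppose $\kappa_*<\infty$. By Proposition~\ref{pr:positive} there are finitely many $c_i\in\R$ and $|h_i|<\kappa_*$ such that
\[
j_\kappa=\sum_ic_i\,X_{\kappa-h_i}\wedge Y_{\kappa+h_i}
\]
satisfies $j_\kappa\ge c>0$ on $S$ for real $\kappa$ near $\kappa_*$. This function has degree $6\kappa+3$. For real $\kappa<\kappa_*$ near $\kappa_*$, Lemma~\ref{la:commute} gives
\[
I(\kappa):=\int_{\hn U>1}j_\kappa\,d\nu=\sum_ic_i\,\av{X_{\kappa-h_i}}\wedge\av{Y_{\kappa+h_i}}-\int_{\hn U\le1}j_\kappa\,d\nu .
\]
Since $3(\kappa_*+|h_i|)+2<6\kappa_*+3$, the right-hand side is holomorphic near a small closed disc $\{|\kappa-\kappa_*|\le2\rho\}$.

Fix $\kappa_0\in(\kappa_*-\rho,\kappa_*)$ and put
\[
a_n=\frac1{n!}\int_{\hn U>1}\hn U^{6\kappa_0+3}\,(6\log\hn U)^n\,d\nu<\infty .
\]
By Cauchy's estimates, the $n$-th Taylor coefficients at $\kappa_0$ of $I$ and of $j_\kappa|_S$ are bounded by $C\rho^{-n}$, with $C$ independent of $\kappa_0$. Write $j_\kappa(U)$ as $\hn U^{6\kappa+3}$ times its value at the corresponding point of $S$, and apply Leibniz' rule under the integral. This gives
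\[
c\,a_n\le C\rho^{-n}+C\sum_{k=1}^n\rho^{-k}a_{n-k}.
\]
Choose $\tau\in(0,\rho)$ with $C\sum_{k\ge1}(\tau/\rho)^k\le c/2$. Multiplying by $\tau^n$ and summing, we see that the partial sums of $\sum a_n\tau^n$ are bounded. Hence $\av{\hn U^{6(\kappa_0+\tau)+3}}<\infty$. As $\tau$ does not depend on $\kappa_0$, this contradicts the definition of $\kappa_*$.
\end{proof}

\subsection{Exponential moments}

Put $t=\frac23u^{3/2}$, which is imaginary for $u<0$, and let $\varrho=\max|v\pm t|$. Thus $\varrho=|v|+t$ for $u\ge0$, $\varrho^2=v^2+|t|^2$ for $u<0$, and $\varrho\approx\hn U^3$. Set
\[
N_j=\av{\varrho^j},\qquad T_n=2^{-n}\sum_{j=0}^n\binom njN_jN_{n-j}.
\]
By H\"older's inequality $j\mapsto N_jN_{n-j}$ is log-convex on $[0,n]$. In particular it is at most $N_n$.

For $k\in\C$ let $f_1,f_2$ be the solutions of $f''=k^2uf$ whose data $(f,f')$ at $u=0$ are $(1,0)$ and $(0,1)$. The entropy pairs
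\[
\Phi_k=e^{kv}(f_1,f_1'/k)=\sum_{j\ge0}\Phi^j\frac{k^j}{j!},\qquad
\Psi_k=e^{kv}(kf_2,f_2')=\sum_{j\ge0}\Psi^j\frac{k^j}{j!}
\]
are entire in $k$. We have $\Phi^0=(1,0)$ and $\Psi^0=(0,1)$. For $j\ge1$, the coefficients $\Phi^j$ and $\Psi^j$ are polynomial entropy pairs of degrees $(3j,3j+1)$ and $(3j-1,3j)$. Any two of them commute, by \eqref{eq:poly}, Lemma~\ref{la:commute} and Proposition~\ref{pr:moments}.

Every solution of Airy's equation $A''=\theta A$ satisfies
\[
|A|+|A'|\aleq(1+|\theta|)^{1/4}\exp|\Re\tfrac23\theta^{3/2}|\qquad\text{on }\C;
\]
see \cite[Chapter 11]{O74} for this and the other Airy asymptotics used below. Hence $|\Phi_k|+|\Psi_k|\aleq(1+|k|)^Ce^{|k|}$ on $\{\varrho=1\}$. Cauchy's estimates on $|k|=j$ give
\begin{equation}\label{eq:coef}
|\Phi^j|+|\Psi^j|\aleq(1+j)^C\qquad\text{on }\{\varrho=1\}.
\end{equation}

\begin{lemma}\label{la:recursion}
For all positive multiples $n$ of $4$ we have $N_n\aleq n^C2^{n/2}T_n$. If $\nu(u<0)=0$, then $N_n\aleq n^CT_n$.
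\end{lemma}

\begin{proof}
Let $f=f_1f_2$. We use three identities:
\begin{gather*}
\Phi_k\wedge\Psi_k=e^{2kv},\qquad\Phi_k\wedge\Psi_{-k}=f',\\
k\,(\Phi_k\wedge\partial_k\Psi_k-\partial_k\Phi_k\wedge\Psi_k)=2k^2e^{2kv}\int_0^u\!\int_0^{u'}f .
\end{gather*}
The first two are immediate. For the third, scaling gives $k\partial_kf_1=\frac23uf_1'$ and $k\partial_kf_2=\frac23(uf_2'-f_2)$. So its left-hand side is $e^{2kv}\Xi$, where
\[
\Xi=\tfrac43u\,q+\tfrac13(f'-1),\qquad q=f_1'f_2'-k^2uf .
\]
From $q'=-k^2f$ and $f''=2q+4k^2uf$ we find $\Xi'=2q$, and $\Xi(0)=q(0)=0$. More precisely, $e^{2kv}\Xi$ is $k(\partial_k\Phi_k\wedge\Psi_k-\Phi_k\wedge\partial_k\Psi_k)$, the left-hand side with its sign reversed. Since $\Xi''=-2k^2f$, the third identity follows.

Write $f=u\sum_{i\ge0}c_i(2kt)^{2i}/(2i)!$. The equation $f'''=4k^2uf'+2k^2f$ gives $c_0=1$ and
\[
\frac{c_{i+1}}{c_i}=\frac{9(12i+6)(2i+1)(2i+2)}{16(3i+2)(3i+3)(3i+4)}=1+O\Big(\frac1{1+i}\Big).
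\]
Thus $c_i\ageq(1+i)^{-C}$. For weights $\gamma_j$ put $\Pi[\gamma_j]=2^{-n}\sum_j\binom nj\gamma_j\,\Phi^j\wedge\Psi^{n-j}$. Comparing coefficients of $k^n$ in the three identities, we obtain
\begin{gather*}
\Pi[1]=v^n,\qquad\Pi[(-1)^j]=(\tfrac{3n}2+1)\,c_{n/2}\,|t|^n,\\
Z:=\Pi[n-2j]=\sum_{i=1}^{n/2}c_i'\binom n{2i}t^{2i}v^{n-2i},\qquad\text{where }c_i'\approx c_{i-1}.
\end{gather*}
By \eqref{eq:coef} and homogeneity,
\[
|\av{\Phi^j}\wedge\av{\Psi^{n-j}}|\aleq n^C\big(N_jN_{n-j}+N_{j+1/3}N_{n-j-1/3}\big),
\]
and the last term is absent for $j=n$. For $j<n$ it is at most $N_jN_{n-j}+N_{j+1}N_{n-j-1}$, by log-convexity. Since the pairs commute, we conclude that
\[
\av{v^n}+\av{|t|^n}+|\av Z|\aleq n^CT_n .
\]
On $\{u<0\}$ we have $\varrho^n\le2^{n/2}(v^n+|t|^n)$, and $|Z|\aleq n^C\varrho^n$ by \eqref{eq:coef}. On $\{u\ge0\}$ all terms of $Z$ are nonnegative, so $\varrho^n\aleq n^C(v^n+Z)$. Therefore
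\[
\int_{u<0}\varrho^n\,d\nu\aleq n^C2^{n/2}T_n,\qquad
\int_{u\ge0}\varrho^n\,d\nu\aleq n^C\Big(T_n+\int_{u<0}\varrho^n\,d\nu\Big).
\]
Both claims follow.
\end{proof}

\begin{proposition}\label{pr:exp}
We have $\av{e^{k\varrho}}<\infty$ for all $k>0$. If $\nu(u<0)=0$, then $\nu$ has compact support.
\end{proposition}

\begin{proof}
Choose $\delta>0$ with $\sum_{j\le\delta n}\binom nj\le2^{n/4}$ for all $n$. For large $n$, the terms with $\min\{j,n-j\}\le\delta n$ in the first estimate of Lemma~\ref{la:recursion} can be absorbed on the left. With $\beta_n=(N_n/n!)^{1/n}$ this gives
\[
\beta_n\le2^{-1/3}\max_{\delta n<j<(1-\delta)n}\beta_j
\]
for large multiples $n$ of $4$. Since $N_n^{1/n}$ is nondecreasing, we have $\beta_n\le(1+o(1))\beta_{n'}$ for $n\le n'\le n+3$. So $\beta_n\le2^{-1/4}\max_{\delta n<j<n}\beta_j$ for all large $n$. It follows that $\beta_n$ is bounded, and then that $\beta_n\to0$. This proves the first claim.

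Now let $\nu(u<0)=0$. In the second estimate of Lemma~\ref{la:recursion}, the terms with $|j-\frac n2|>\frac n4$ have total binomial weight at most $2e^{-n/8}$ and can be absorbed. For the others, $N_jN_{n-j}\le N_{n/4}N_{3n/4}\le N_{n/4}N_n^{3/4}$. Hence
\[
\|\varrho\|_{L^n(\nu)}\le(Cn^C)^{4/n}\,\|\varrho\|_{L^{n/4}(\nu)}.
\]
Iterating along the powers of $4$ gives $\varrho\in L^\infty(\nu)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{th:young}]
By \eqref{eq:coef} and Proposition~\ref{pr:exp}, the series for $\Phi_k$ and $\Psi_k$ and their products can be integrated term by term. So any two pairs of the form
\begin{equation}\label{eq:exp}
e^{kv}(f,f'/k),\qquad f''=k^2uf,\quad k\in\C\setminus\{0\},
\end{equation}
commute.

\underline{Step 1: the subsonic region.} Suppose $\vartheta=\nu(u<0)>0$. For $k\ge1$ put $\theta=-k^{2/3}u$. Take \eqref{eq:exp} with $\pm ik$ in place of $k$ and with $f=\Bi(\theta)$. The commutation of these two pairs gives
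\[
\av{\Bi(\theta)\Bi'(\theta)}=\Re\Big(\av{e^{ikv}\Bi(\theta)}\,\av{e^{-ikv}\Bi'(\theta)}\Big)\le\av{|\Bi(\theta)|}\,\av{|\Bi'(\theta)|}.
\]
The set $\{u\ge0\}$ contributes $O(k)$ to each integral. The integrals $I_0,I_1$ of $\Bi(\theta)$ and $\Bi'(\theta)$ over $\{u<0\}$ grow at least exponentially in $k$. Both functions are positive and increasing for $\theta>0$, so Chebyshev's integral inequality yields
\[
I_0I_1/\vartheta\le(I_0+Ck)(I_1+Ck)+Ck .
\]
Letting $k\to\infty$, we get $\vartheta=1$. The commutation of $(u,v)$ and $(v,u^2/2)$ reads
\[
\iint\Big(\frac{u+u'}2(u-u')^2-(v-v')^2\Big)\,d\nu(U)\,d\nu(U')=0 .
\]
For $u,u'<0$ the integrand is negative unless $U=U'$. So $\nu$ is a Dirac mass.

\underline{Step 2: the closed supersonic region.} Let $\nu(u<0)=0$, so that $\supp\nu$ is compact. We follow DiPerna \cite{D83}, with entropies whose asymptotics are uniform up to $u=0$.

Let $A=\Bi+2\Ai$. Then $A'(0)<0$, and $A\approx(1+\theta)^{-1/4}e^{\psi}$ for $\theta\ge0$, where $\psi=\frac23\theta^{3/2}$. The function $\Gamma=\sqrt\theta A-A'$ satisfies $\Gamma(0)>0$ and $(e^\psi\Gamma)'=e^\psi A/(2\sqrt\theta)$. Hence $\Gamma\approx(1+\theta)^{-5/4}e^\psi$. For $k\ge1$ and $\theta=k^{2/3}u$ set
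\[
(Q_k,E_k)=e^{kv}\big(A(\theta),k^{-1/3}A'(\theta)\big),\quad
(Q_{-k},E_{-k})=e^{-kv}\big(\Ai(\theta),-k^{-1/3}\Ai'(\theta)\big).
\]
With the Riemann invariant $r=v+t$, we have on $\supp\nu$
\begin{gather}
k^{-1}e^{\pm kr}\aleq Q_{\pm k}\aleq e^{\pm kr},\qquad|E_{\pm k}-\sqrt u\,Q_{\pm k}|\aleq k^{-1/3}Q_{\pm k},\label{eq:lax1}\\
\sqrt u\,Q_k-E_k\ageq k^{-2}e^{kr}.\label{eq:lax2}
\end{gather}

Let $r_-$ and $r_+$ be the minimum and the maximum of $r$ on $\supp\nu$, and suppose $r_-<r_+$. Along a sequence $k\to\infty$, the probability measures $Q_{\pm k}\nu/\av{Q_{\pm k}}$ converge to measures $\nu_\pm$ carried by $\{r=r_\pm\}$. Moreover $\av{E_{\pm k}}/\av{Q_{\pm k}}\to c_\pm:=\int\sqrt u\,d\nu_\pm$. Dividing the commutation relation by $\av{Q_{\pm k}}$, we find for every pair $(Q,E)$ of the form \eqref{eq:exp} that
\begin{equation}\label{eq:trace}
\int(E-\sqrt u\,Q)\,d\nu_\pm=\av E-c_\pm\av Q .
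\end{equation}
Take the upper sign and the pair $(Q_{-k},E_{-k})$, and divide by $\av{Q_{-k}}$. By \eqref{eq:lax1} the left-hand side tends to zero, so $c_-=c_+$. Then \eqref{eq:trace} for $(Q_k,E_k)$, together with \eqref{eq:lax1} and \eqref{eq:lax2}, gives $k^{-2}e^{kr_+}\aleq e^{kr_-}$. This is false for large $k$.

So $v+t$ is constant on $\supp\nu$. The family \eqref{eq:exp} is invariant under $(Q,E)(u,v)\mapsto(Q,-E)(u,-v)$, so $v-t$ is constant as well. Hence $\nu$ is a Dirac mass.
\end{proof}

\section{Proof of Compactness, Theorem~\ref{th:compactness}}\label{s:compact}

\begin{proof}[Proof of Theorem~\ref{th:compactness}]
By \eqref{eq:scale} we have $|H_z(U)|\aleq1+\hn U^5$, so $H_z(U_n)$ is bounded in $L^{6/5}_{loc}$. The distributions $R^z_n-\D H_z(U_n)$ are thus bounded in $W^{-1,6/5}_{loc}$, and they are nonnegative for large $n$. By Murat's lemma, Lemma~\ref{la:murat}$(a)$, the sequence $\D H_z(U_n)$ is relatively compact in $W^{-1,q}_{loc}$ for $1<q<\frac65$.

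Let $X=H_{z_1}-H_{z_0}$. By Lemma~\ref{la:basic}$(a)$ its components are $O(1+\hn U)$ and $O(1+\hn U^2)$. So $X(U_n)$ is bounded in $L^3_{loc}$, and $\D X(U_n)$ is relatively compact in $H^{-1}_{loc}$ by Lemma~\ref{la:murat}$(b)$. If $X'$ is another such difference, then $(X\wedge X')(U_n)$ is bounded in $L^2_{loc}$.

Pass to a subsequence that generates a Young measure $\nu_{x,y}$; see Lemma~\ref{la:ym}. For almost every $(x,y)$ we have $\int(|u|^3+v^2)\,d\nu_{x,y}<\infty$. By the div-curl lemma, $X$ and $X'$ commute with respect to $\nu_{x,y}$ almost everywhere. Taking a countable dense set of parameters and using continuity, we may choose the exceptional set independently of the parameters. Differentiating $X$ in $\Re z_1$ and $\Im z_1$ gives $\Im M_{z_1}$ and $\Re M_{z_1}$, and likewise for $X'$. So Theorem~\ref{th:young} applies, and $\nu_{x,y}$ is a Dirac mass almost everywhere.

Hence a further subsequence converges almost everywhere to some $U$. Then $H_z(U_n)\to H_z(U)$ in $L^1_{loc}$, which gives \eqref{eq:entropy}.
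\end{proof}

\section{Proof of Existence, Theorem~\ref{th:existence}}\label{s:exist}

The substitution $\varphi(x,y)=K\hat\varphi(x,\sqrt Ky)$ replaces $K$ by $1$ and $F$ by $K^{-3/2}F$. By \eqref{eq:scale} it preserves the family \eqref{eq:entropy}. So we assume $K=1$, and we put
\[
U_\infty=(-1,0),\qquad w=u+1,\qquad e(U)=w^2+|w|^3+v^2 .
\]

\subsection{A coercive entropy}

\begin{lemma}\label{la:coercive}
For small $\delta>0$, the pair $(Q,E)=H_{3i\delta^3}+\delta\,(v,u^2/2)$ satisfies
\[
B(U):=w\,\big(E(U)-E(U_\infty)\big)-v\,Q(U)\ge c_\delta\, e(U)\qquad\forall U\in\R^2
\]
with some $c_\delta>0$.
\end{lemma}

\begin{proof}
The multipliers are $a=\delta-\eta$ and $b=-\xi\eta$.

\underline{The case $u\le0$.} Here \eqref{eq:reim} gives $\eta^3\ge9\delta^3$, so $-a\ge\max\{\delta,\eta/2\}$. We integrate \eqref{eq:pair} along the segment $U_\theta=U_\infty+\theta(w,v)$, which lies in $\{u\le0\}$, and find
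\[
B=\int_0^1a(U_\theta)\,(u_\theta w^2-v^2)\,d\theta\ge\delta\Big(v^2+\frac{1+|u|}2\,w^2\Big)\ageq e(U).
\]

\underline{The case $u\ge0$.} By \eqref{eq:reim}, $E_v=b$ has the sign of $v$. Hence $E(u,v)\ge E(u,0)$. On the axis $v=0$ we have $\xi=0$ and $Q=0$. At the points $(u',0)$ we have $-a\ge\frac12|u'|^{1/2}$ if $u'\le0$, and $u'\eta\le3\delta^3$ if $u'\ge0$. So for small $\delta$,
\[
E(u,0)-E(U_\infty)=\int_{-1}^uu'a(u',0)\,du'\ge\frac15+\frac\delta2u^2-3\delta^3u\ge\frac16+0.49\,\delta u^2 .
\]
Since $w\ge\max\{1,u\}$, it follows that
\begin{equation}\label{eq:Blow}
B\ge\frac16+0.49\,\delta u^3-\delta v^2+v\int_0^v\eta(u,v')\,dv' .
\end{equation}
The last term is nonnegative, so we are done if $v^2\le0.48\,u^3$.

Let $v^2>0.48\,u^3$. Maximizing over $\xi$ in the second equation of \eqref{eq:reim} gives $|v'|\le\frac23(u+\eta^2)^{3/2}$ at the point $(u,v')$. Hence, for $v'$ between $0.98\,v$ and $v$,
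\[
\eta(u,v')^2\ge\big(1.47^{2/3}-0.48^{-1/3}\big)|v|^{2/3},
\]
and the bracket is positive. So the last term in \eqref{eq:Blow} is at least $c|v|^{7/3}$, with an absolute constant $c>0$. As $v^2\le1+|v|^{7/3}$, the claim follows if $\delta\le\min\{\frac1{12},\frac c2\}$.
\end{proof}

We fix this pair. With $a_\infty=a(U_\infty)$, define the vector fields
\[
Z=(E-E(U_\infty),-Q),\qquad Z'=Z-a_\infty\big(\tfrac12(u^2-1),-v\big).
\]
Since $b(U_\infty)=0$, the field $Z'$ vanishes to second order at $U_\infty$. Together with \eqref{eq:scale} this gives
\begin{equation}\label{eq:growth}
\begin{gathered}
|a|\aleq1+e^{1/6},\qquad|a|\sqrt\sigma+|b|\aleq1+e^{1/3},\qquad|Q|\aleq1+e^{2/3},\\
|Z|^2\aleq e+e^{5/3},\qquad|Z'|+(a-a_\infty)^2\sigma+b^2\aleq e,
\end{gathered}
\end{equation}
where $e=e(U)$.

\subsection{The viscous problem}

Let $M\ge1$. Let $G\in C_c^\infty((-M,M)^2)$ satisfy
\begin{equation}\label{eq:G}
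\int_\R G(x,0)\,dx=0,\qquad\|G\|_{L^3(\R^2_+)}+\|G_x\|_{L^{3/2}(\R^2_+)}+\|G_y\|_{L^{6/5}(\R^2_+)}\le M .
\end{equation}
This function will carry the boundary data. In this subsection the constants in $\aleq$ depend only on $M$. The constants $C_G$ may depend on $G$, but not on $\eps$.

Let $L=1/\eps>2M$ and $\T=(\R/L\Z)^2$. Let $\bar G$ be the periodic function that equals $\operatorname{sgn}(y)G(x,|y|)$ on $(-\frac L2,\frac L2)^2$. On that square put $S_1=G_y(x,|y|)$ and $S_2=-\bar G_x$. All three functions are bounded and have mean zero.

\begin{lemma}\label{la:viscous}
System \eqref{eq:visc} has a solution $(u,\tv)$ on $\T$ that belongs to $W^{2,p}$ for all $p<\infty$. The function $w=u+1$ is even in $y$, the function $\tv$ is odd in $y$, both have mean zero, and
\begin{equation}\label{eq:D}
D:=\eps\int_\T\big(\sigma|\nabla u|^2+|\nabla\tv|^2\big)=\int_\T(S_1w+S_2\tv).
\end{equation}
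\end{lemma}

\begin{proof}
Consider the Banach space of continuous pairs $(w,\tv)$ with these symmetries and with mean zero. Map $(w,\tv)$ to the solution $(w',\tv')$ of mean zero of the linear equations
\[
\eps\dv(\sigma(u)\nabla w')=(u^2/2)_x-\tv_y-S_1,\qquad\eps\Delta\tv'=\tv_x-u_y-S_2 .
\]
By De Giorgi's theorem and uniqueness, this map is compact and continuous.

Let $(w,\tv)$ be a fixed point of $\theta$ times the map, with $\theta\in[0,1]$. Test the equations with $w$ and $\tv$ and add. The first order terms cancel, and we get \eqref{eq:D} with a factor $\theta$ on the right. Since $\sigma\ge\sqrt\eps$, such fixed points are bounded in $H^1$, hence in every $L^p$ with $p<\infty$. Now $\dv(\sigma\nabla u)=\Delta\int_0^u\sigma$. So the Calder\'on--Zygmund estimates bound them in $W^{1,p}$, and thus uniformly. Schaefer's theorem gives a solution for $\theta=1$. A second application of these estimates gives $W^{2,p}$, because the inverse of $u\mapsto\int_0^u\sigma$ is locally $C^{1,1}$.
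\end{proof}

\begin{proposition}\label{pr:apriori}
There is $\eps_0(G)>0$ such that $\int_\T e(u,\tv)\le C(M)$ for all $\eps\le\eps_0(G)$.
\end{proposition}

\begin{proof}
All functions of the state are evaluated at $(u,\tv)$, and all norms are taken on $\T$. Put $\Lambda=1+\int e$. By \eqref{eq:D}, we have $D\le C_G\Lambda^{1/2}$.

\underline{Step 1: bounds that depend on $\eps$.} We use Ladyzhenskaya's inequality in the scale invariant form
\[
\|h\|_4^4\aleq\|h\|_2^2\big(\|\nabla h\|_2^2+L^{-2}\|h\|_2^2\big)
\]
for $h=\tv$ and for $h=(|w|-2)_+^{3/2}$. In both cases $\|h\|_2^2\le\Lambda$ and $\|\nabla h\|_2^2\aleq D/\eps$. We also have $L^{-2}\|h\|_2^2\aleq D/\eps$. For $\tv$ this is Poincar\'e's inequality. For the second function let $\Theta(u)=u|u|^{1/2}$, so that $|u-u'|^3\aleq|\Theta(u)-\Theta(u')|^2$. As $w$ has mean zero,
\[
\int|w|^3\le L^{-2}\iint|u(p)-u(p')|^3\,dp\,dp'\aleq L^2\int|\nabla\Theta(u)|^2\aleq L^2D/\eps .
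\]
Hence $\int e^2\le C_G\,\eps^{-1}\Lambda^{3/2}$, and by interpolation
\begin{equation}\label{eq:ep}
\int e^p\le C_G\,\eps^{1-p}\Lambda^{(p+1)/2},\qquad1\le p\le2 .
\end{equation}
Since $\sigma\ge\sqrt\eps$, the second equation of \eqref{eq:visc} gives $\|\eps\Delta\tv\|_2\le C_G\,\eps^{-3/4}\Lambda^{1/4}$. With the inequality $\|\nabla\tv\|_3\aleq\|\nabla\tv\|_2^{2/3}\|\Delta\tv\|_2^{1/3}$ we obtain
\begin{equation}\label{eq:grad}
\|\eps\nabla\tv\|_2\le C_G\,\eps^{1/2}\Lambda^{1/4},\qquad\|\eps\nabla\tv\|_3\le C_G\,\eps^{1/12}\Lambda^{1/4}.
\end{equation}

\underline{Step 2: the potential.} By the second equation of \eqref{eq:visc}, there is a Lipschitz function $\phi$ on $\T$ with $\phi(0)=0$ and
\[
\nabla\phi=(w+\eps\tv_y,\ \tv+\bar G-\eps\tv_x).
\]
For $\eps\le\eps_0(G)$, \eqref{eq:grad} and \eqref{eq:ep} with $p=\frac32$ give
\begin{equation}\label{eq:phi}
\|\nabla\phi\|_2+\|\phi_x\|_3\aleq\Lambda^{1/2},\qquad\|\nabla\phi\|_3\le C_G\,\eps^{-1/6}\Lambda^{5/12}.
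\end{equation}
Let $\phi_R$ be the moving average of $\phi$ over squares of side $R=\min\{\Lambda,L\}$. It is constant if $R=L$. By Lemma~\ref{la:morrey},
\begin{equation}\label{eq:phiR}
\|\phi-\phi_R\|_\infty+\sup_{[-M,M]^2}(|\phi|+|\phi_R|)\aleq\Lambda^{1/2}\log(2\Lambda),\qquad\|\nabla\phi_R\|_\infty\aleq\Lambda^{-1/2}.
\end{equation}

\underline{Step 3: the dissipation.} Adding a multiple of $(v,u^2/2)$ to a pair does not change $\mu$. So for small $\eps$, Lemma~\ref{la:sign} gives $\mu\ge0$ and
\begin{equation}\label{eq:two}
\dv(Z-V)=-\mu+\mathcal S,\qquad\dv(Z'-V')=-\mu+\mathcal S',
\end{equation}
where $\mathcal S=aS_1+bS_2$, $\mathcal S'=\mathcal S-a_\infty S_1$ and $V'=V-\eps a_\infty\sigma\nabla u$. By \eqref{eq:growth}, \eqref{eq:G} and H\"older's inequality,
\[
\|\mathcal S\|_1+\|\mathcal S'\|_1\aleq\Lambda^{1/3},\qquad\|Z'\|_1+\|V'\|_1\aleq\Lambda+(\eps D\Lambda)^{1/2}\aleq\Lambda .
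\]
Because $\mu$ has a sign, $\|\mu\|_1=\int\mathcal S\aleq\Lambda^{1/3}$. We test the second identity in \eqref{eq:two} with $\phi_R$ and use \eqref{eq:phiR}. This gives
\begin{equation}\label{eq:phimu}
\Big|\int\phi\mu\Big|=\Big|\int(\phi-\phi_R)\mu+\int(Z'-V')\cdot\nabla\phi_R+\int\phi_R\,\mathcal S'\Big|\aleq\Lambda^{5/6}\log(2\Lambda).
\end{equation}

\underline{Step 4: closing the estimate.} Testing the first identity in \eqref{eq:two} with $\phi$, we get
\[
\int B=\int\phi\mu-\int\phi\,\mathcal S+\int Q\,\bar G+\int V\cdot\nabla\phi-\eps\int Z\cdot(\tv_y,-\tv_x).
\]
The first term on the right is bounded by \eqref{eq:phimu}. The second is $\aleq\Lambda^{5/6}\log(2\Lambda)$ and the third is $\aleq\Lambda^{2/3}$. For the last two we use \eqref{eq:growth} and \eqref{eq:ep}--\eqref{eq:phi}:
\begin{align*}
\int|V||\nabla\phi|&\aleq(\eps D)^{1/2}\Big(\|\nabla\phi\|_2+\Big(\int e^2\Big)^{1/6}\|\nabla\phi\|_3\Big)\le C_G\,\eps^{1/6}\Lambda^{11/12},\\
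\eps\int|Z||\nabla\tv|&\aleq\|\eps\nabla\tv\|_2\Big(\int(e+e^{5/3})\Big)^{1/2}\le C_G\,\eps^{1/6}\Lambda^{11/12}.
\end{align*}
By Lemma~\ref{la:coercive} we conclude that $\Lambda\aleq\Lambda^{11/12}$ for $\eps\le\eps_0(G)$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{th:existence}]
\underline{Step 1: the boundary data.} Let $d(x)=\dist(x,\Sigma)$. By \eqref{eq:profile} we have $|F'|\aleq d^{-1/2}$, and $\int F'=0$. Take $\chi\in C_c^\infty((-1,1))$ with $\chi(0)=1$, and put $G(x,y)=F'(x)\chi(y/d(x)^{3/2})$ on $\R^2_+$. This function is supported in $\{0\le x\le1,\ y\le d^{3/2}\}$, where
\[
|G|\aleq d^{-1/2},\qquad|G_x|\aleq d^{-3/2},\qquad|G_y|\aleq d^{-2}.
\]
Since $d^{-3/4}$ and $d^{-9/10}$ are integrable on $[0,1]$, the three norms in \eqref{eq:G} are finite. The trace of $G$ is $F'$.

Translating in $y$ and mollifying, we approximate $G$ in these norms by smooth functions $G_n$ with uniformly bounded supports. Then $G_n(\cdot,0)\to F'$ in $L^1(\R)$. After subtracting multiples of a fixed test function that tend to zero, the $G_n$ satisfy \eqref{eq:G} with one constant $M$.

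\underline{Step 2: compactness.} Choose $\eps_n\le\eps_0(G_n)$ with $\eps_n\to0$. Let $(u_n,\tv_n)$ be given by Lemma~\ref{la:viscous}, and put $U_n=(u_n,v_n)=(u_n,\tv_n+G_n)$ on the upper half $\Omega_n$ of the period square. The sets $\Omega_n$ exhaust $\R^2_+$. By Proposition~\ref{pr:apriori},
\begin{equation}\label{eq:final}
\sup_n\int_{\Omega_n}e(U_n)<\infty ,
\end{equation}
and the quantity \eqref{eq:D} satisfies $D_n\le C_{G_n}$. We may thus take $\eps_n$ so small that
\begin{equation}\label{eq:small}
\eps_nD_n+\eps_n\|G_n\|_{C^2}\to0 .
\end{equation}
In $\Omega_n$ the field $U_n$ solves \eqref{eq:visc} with the sources $0$ and $-\eps_n\Delta G_n$. Fix $z\in\C_+$. For large $n$, Lemma~\ref{la:sign} gives
\[
\D H_z(U_n)\le\dv V_n-\eps_n\,b(U_n)\,\Delta G_n ,
\]
where now $a,b$ are the multipliers of $H_z$. The quantity $|a|\sqrt\sigma+|b|\aleq1+\hn{U_n}^2$ is bounded in $L^3_{loc}$. So by \eqref{eq:small} both $V_n$ and the last term tend to zero in $L^{6/5}_{loc}$.

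We apply Theorem~\ref{th:compactness} on an exhaustion of $\R^2_+$ and take a diagonal subsequence. It converges almost everywhere to a field $U$ that satisfies \eqref{eq:entropy}. By \eqref{eq:final} we have $e(U)\in L^1(\R^2_+)$. Moreover $u_n\to u$ in $L^2$ and $v_n\to v$ in $L^1$ on every bounded subset of $\R^2_+$.

\underline{Step 3: the equations.} From $\partial_xv_n-\partial_yu_n=\eps_n\Delta\tv_n$ we get $v_x=u_y$. So $(u+1,v)=\nabla\varphi$. By Lemma~\ref{la:morrey}, $\varphi$ is continuous up to the boundary.

Let $\zeta\in C_c^\infty(\R^2)$. For large $n$, test the first equation for $(u_n,\tv_n)$ with $\zeta(x,|y|)$, and integrate the source term by parts. With $w_n=u_n+1$ this gives
\[
\int_{\R^2_+}\Big((w_n-\tfrac12w_n^2)\zeta_x+v_n\zeta_y\Big)+\int_\R G_n(x,0)\zeta(x,0)\,dx=-\eps_n\int_{\R^2_+}\sigma\nabla u_n\cdot\nabla\zeta .
\]
The right-hand side is $O((\eps_nD_n)^{1/2})$, so in the limit we obtain \eqref{eq:weak}. Finally, \eqref{eq:classical} follows from Lemma~\ref{la:basic}$(b)$.
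\end{proof}

\section*{Remarks and open questions}

\begin{itemize}
\item By Theorem~\ref{th:compactness}, solutions of \eqref{eq:sys} and \eqref{eq:entropy} are stable under weak convergence in $L^3_{loc}\times L^2_{loc}$, whatever the shape of their sonic sets.
\item Theorem~\ref{th:existence} concerns symmetric flow. Lifting flow with a Kutta condition is not covered, since nonzero circulation makes the energy infinite.
\item The condition $K>0$ is used in Lemma~\ref{la:coercive}. Theorem~\ref{th:compactness} does not involve $K$, but sonic and supersonic free streams would need a different a priori estimate.
\item We do not prove that the solutions are unique or locally bounded. We also do not know whether the physical viscosity $\eps\varphi_{xxx}$ leads to the same class of solutions, because Lemma~\ref{la:sign} uses the form of \eqref{eq:visc}.
\item The proof relies on the cubic \eqref{eq:cubic}, and it does not treat the full potential equation.
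\end{itemize}

\appendix
\section{On Compactness and Sobolev Functions}

The first three lemmas are standard; see \cite{E90}. Part $(a)$ of the first is due to Murat \cite{Mu81}, with a short proof by Brezis \cite{Br81}. Its local form for general $p$ is also the case $s=1$ of \cite[Theorem 5.3]{ARS20}. Throughout, $\Omega\subset\R^2$ is open.

\begin{lemma}[Murat]\label{la:murat}\leavevmode
\begin{enumerate}[$(a)$]
\item Let $1<q<p<\infty$. A sequence of nonnegative distributions that is bounded in $W^{-1,p}_{loc}(\Omega)$ is relatively compact in $W^{-1,q}_{loc}(\Omega)$.
\item Let $1<q<2<p$. A sequence that is relatively compact in $W^{-1,q}_{loc}(\Omega)$ and bounded in $W^{-1,p}_{loc}(\Omega)$ is relatively compact in $H^{-1}_{loc}(\Omega)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Div-curl lemma \cite{Mu78,T79}]
Let $(Q_n,E_n)$ and $(Q_n',E_n')$ converge weakly in $L^2_{loc}(\Omega)$ to $(Q,E)$ and $(Q',E')$. Assume that $\partial_xE_n-\partial_yQ_n$ and $\partial_xE'_n-\partial_yQ'_n$ are relatively compact in $H^{-1}_{loc}(\Omega)$. Then $Q_nE_n'-E_nQ_n'\to QE'-EQ'$ in the sense of distributions.
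\end{lemma}

\begin{lemma}[Young measures \cite{Ba89}]\label{la:ym}
Let $U_n$ be bounded in $L^2_{loc}(\Omega;\R^2)$. Then there are a subsequence and probability measures $\nu_{x,y}$ with the following property. If $f$ is continuous and $f(U_n)$ is locally equi-integrable, then $f(U_n)\rightharpoonup\int f\,d\nu_{x,y}$ in $L^1_{loc}(\Omega)$. If almost every $\nu_{x,y}$ is a Dirac mass, the subsequence converges locally in measure.
\end{lemma}

\begin{lemma}\label{la:morrey}
If $\phi_x\in L^3$ and $\phi_y\in L^2$ on a unit square, then $\phi$ is continuous on the closed square, and its oscillation is $\aleq\|\phi_x\|_3+\|\phi_y\|_2$. On a torus of side $L$, the moving average $\phi_R$ over squares of side $R\in[1,L]$ satisfies
\[
\|\phi-\phi_R\|_\infty\aleq\|\phi_x\|_3+\log(2R)\,\|\nabla\phi\|_2,\qquad\|\nabla\phi_R\|_\infty\le R^{-1}\|\nabla\phi\|_2 .
\]
\end{lemma}

\begin{proof}
By the inequalities of Poincar\'e and H\"older, the mean oscillation of $\phi$ on a rectangle of width $\alpha$ and height $\beta$ is
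\[
\aleq\alpha(\alpha\beta)^{-1/3}\|\phi_x\|_3+\beta(\alpha\beta)^{-1/2}\|\phi_y\|_2 .
\]
For $\alpha=2^{-5j}$ and $\beta=2^{-7j}$ both factors equal $2^{-j}$. Summing over nested rectangles gives the first claim. On any square the mean oscillation is $\aleq\|\nabla\phi\|_2$. Summing over the dyadic scales between $1$ and $R$ gives the second claim. The last one is the Cauchy--Schwarz inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARS20} H. Antil, C. N. Rautenberg, and A. Schikorra. On a fractional version of a Murat compactness result and applications. arXiv preprint, 2020.

\bibitem{Ba89} J. M. Ball. A version of the fundamental theorem for Young measures. In \emph{PDEs and Continuum Models of Phase Transitions}, Lecture Notes in Phys. 344, pages 207--215. Springer, 1989.

\bibitem{B54} L. Bers. Existence and uniqueness of a subsonic flow past a given profile. \emph{Comm. Pure Appl. Math.}, 7:441--504, 1954.

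\bibitem{Br81} H. Brezis. Remarque sur l'article pr\'ec\'edent de F. Murat. \emph{J. Math. Pures Appl.}, 60:321--322, 1981.

\bibitem{CKL00} S. \v Cani\'c, B. L. Keyfitz, and G. M. Lieberman. A proof of existence of perturbed steady transonic shocks via a free boundary problem. \emph{Comm. Pure Appl. Math.}, 53:484--511, 2000.

\bibitem{C10} G.-Q. Chen. On degenerate partial differential equations. arXiv:1005.2713, 2010.

\bibitem{CDSW07} G.-Q. Chen, C. M. Dafermos, M. Slemrod, and D. Wang. On two-dimensional sonic-subsonic flow. \emph{Comm. Math. Phys.}, 271:635--647, 2007.

\bibitem{CGS24} G.-Q. Chen, T. P. Giron, and S. M. Schulz. The Morawetz problem for supersonic flow with cavitation. arXiv:2401.17524, 2024.

\bibitem{CSW08} G.-Q. Chen, M. Slemrod, and D. Wang. Vanishing viscosity method for transonic flow. \emph{Arch. Ration. Mech. Anal.}, 189:159--188, 2008.

\bibitem{CC86} J. D. Cole and L. P. Cook. \emph{Transonic Aerodynamics}. North-Holland, 1986.

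\bibitem{DOW04} C. De Lellis, F. Otto, and M. Westdickenberg. Minimal entropy conditions for Burgers equation. \emph{Quart. Appl. Math.}, 62:687--700, 2004.

\bibitem{D83} R. J. DiPerna. Convergence of approximate solutions to conservation laws. \emph{Arch. Rational Mech. Anal.}, 82:27--70, 1983.

\bibitem{D85} R. J. DiPerna. Compensated compactness and general systems of conservation laws. \emph{Trans. Amer. Math. Soc.}, 292:383--420, 1985.

\bibitem{EO80} B. Engquist and S. Osher. Stable and entropy satisfying approximations for transonic flow calculations. \emph{Math. Comp.}, 34:45--75, 1980.

\bibitem{E90} L. C. Evans. \emph{Weak Convergence Methods for Nonlinear Partial Differential Equations}. CBMS Regional Conf. Ser. in Math. 74. Amer. Math. Soc., 1990.

\bibitem{G73} F. W. Gehring. The $L^p$-integrability of the partial derivatives of a quasiconformal mapping. \emph{Acta Math.}, 130:265--277, 1973.

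\bibitem{L71} P. D. Lax. Shock waves and entropy. In \emph{Contributions to Nonlinear Functional Analysis}, pages 603--634. Academic Press, 1971.

\bibitem{LW07} P. G. LeFloch and M. Westdickenberg. Finite energy solutions to the isentropic Euler equations with geometric effects. \emph{J. Math. Pures Appl.}, 88:389--429, 2007.

\bibitem{LPT94} P.-L. Lions, B. Perthame, and E. Tadmor. Kinetic formulation of the isentropic gas dynamics and $p$-systems. \emph{Comm. Math. Phys.}, 163:415--431, 1994.

\bibitem{M56} C. S. Morawetz. On the non-existence of continuous transonic flows past profiles I. \emph{Comm. Pure Appl. Math.}, 9:45--68, 1956.

\bibitem{M85} C. S. Morawetz. On a weak solution for a transonic flow problem. \emph{Comm. Pure Appl. Math.}, 38:797--817, 1985.

\bibitem{M95} C. S. Morawetz. On steady transonic flow by compensated compactness. \emph{Methods Appl. Anal.}, 2:257--268, 1995.

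\bibitem{Mu78} F. Murat. Compacit\'e par compensation. \emph{Ann. Scuola Norm. Sup. Pisa}, 5:489--507, 1978.

\bibitem{Mu81} F. Murat. L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$. \emph{J. Math. Pures Appl.}, 60:309--322, 1981.

\bibitem{MC71} E. M. Murman and J. D. Cole. Calculation of plane steady transonic flows. \emph{AIAA J.}, 9:114--121, 1971.

\bibitem{O74} F. W. J. Olver. \emph{Asymptotics and Special Functions}. Academic Press, 1974.

\bibitem{T79} L. Tartar. Compensated compactness and applications to partial differential equations. In \emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium, Vol. IV}, pages 136--212. Pitman, 1979.

\bibitem{Z80} V. E. Zakharov. Benney equations and quasiclassical approximation in the method of the inverse problem. \emph{Funct. Anal. Appl.}, 14:89--98, 1980.

\end{thebibliography}

\end{document}
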